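\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\ww}{\mathcal{W}}
\newcommand{\bbx}{\mathbf{X}}
\newcommand{\bby}{\mathbf{Y}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{An Optimal Invariance Theorem for Maxima}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The law of the maximum of $d$ affine functions of bounded independent random variables is determined by the first two moments of the variables, up to a Wasserstein error of order $\log (2d)$ times the largest coefficient. The number of variables does not enter, nothing is assumed about nondegeneracy, and the bound has an optimal form in every moment class. We use it to improve the universality rate for the Sherrington-Kirkpatrick ground state from $N^{-1/6}$ to $N^{-1/2}$ under a third moment condition, and to show that the error term in the Dembo-Montanari-Sen formula for the maximum cut is bounded.
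\end{abstract}

\section{Introduction and results}\label{results}

Chatterjee \cite{C} turned Lindeberg's replacement argument \cite{Li} into an invariance theorem for general smooth functions. Throughout this paper, $\bbx=(X_1,\dots,X_n)$ and $\bby=(Y_1,\dots,Y_n)$ each have independent coordinates, with $\ee X_i=\ee Y_i$ and $\ee X_i^2=\ee Y_i^2<\infty$. For $K>0$ put
\begin{align*}
T_1(K)&=\sum_i\bigl[\ee(X_i^2;|X_i|>K)+\ee(Y_i^2;|Y_i|>K)\bigr],\\
T_2(K)&=\sum_i\bigl[\ee(|X_i|^3;|X_i|\le K)+\ee(|Y_i|^3;|Y_i|\le K)\bigr].
\end{align*}
Let $\lambda_r(f)$ be the supremum of $|\partial_i^pf|^{r/p}$ over all points, all $i$ and $1\le p\le r$. If $g$ has three bounded derivatives, Theorem 1.1 of \cite{C} gives
\[
|\ee g(f(\bbx))-\ee g(f(\bby))|\le C(g)\,[\lambda_2(f)T_1(K)+\lambda_3(f)T_2(K)].
\]
Now let $\mf$ be a finite family, let $\lambda_r(\mf)=\max_{f\in\mf}\lambda_r(f)$, and set
\[
U=\max_{f\in\mf}f(\bbx),\qquad V=\max_{f\in\mf}f(\bby).
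\]
Smoothing the maximum leads to Theorem 1.3 of \cite{C}: for $\alpha\ge1$,
\begin{equation}\label{old}
|\ee g(U)-\ee g(V)|\le C(g)\bigl[\alpha^{-1}\log|\mf|+\alpha\lambda_2(\mf)T_1(K)+\alpha^2\lambda_3(\mf)T_2(K)\bigr].
\end{equation}

The cubic term is needed for general smooth functions, as $\sum x_i^3$ on a bounded cube shows. However, all the maxima and free energies treated in \cite{C} are built from affine functions. For these we shall remove the cubic term, together with the smoothness of $g$.

From now on $\mf$ is a finite family of affine functions on $\rr^n$, and
\[
\lambda=\max_{f\in\mf}\max_i|\partial_if|,\qquad L=\log(2|\mf|).
\]
The constant terms of the functions are arbitrary. We write $\ww(U,V)$ for the Wasserstein distance, that is, the supremum of $|\ee g(U)-\ee g(V)|$ over $1$-Lipschitz $g$. The letter $C$ denotes absolute constants.

\begin{thm}\label{main}
For every $K>0$,
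\[
\ww(U,V)\le C\lambda\Bigl[KL+\sqrt{L\,T_1(K)}\Bigr].
\]
\end{thm}

With $K=1/(\alpha\lambda)$ the right side is at most $C[\alpha^{-1}L+\alpha\lambda^2T_1(K)]$, which is \eqref{old} without its last term. Since $T_1(1/(\alpha\lambda))\le T_1(K)+\alpha\lambda T_2(K)$ for all $K$, the theorem contains \eqref{old}, up to a constant, for every affine family with at least two members. For variables bounded by $1$, the main term $\lambda n^{1/3}L^{2/3}$ that comes from \eqref{old} is replaced by $\lambda L$. More generally:

\begin{cor}\label{moments}
Let $M_p=(\sum_i\ee|X_i|^p+\sum_i\ee|Y_i|^p)^{1/p}$ for $2\le p<\infty$, and let $M_\infty$ be the largest essential supremum of the $|X_i|$ and $|Y_i|$. Then
\[
\ww(U,V)\le C\lambda M_p\,L^{1-1/p}\qquad(2\le p\le\infty).
\]
\end{cor}

A single example shows that this is optimal for every $p$ and every $|\mf|=2^m$ with $1\le m\le n$, even for the difference of the means. Take $m$ disjoint blocks of $k=\lfloor n/m\rfloor$ coordinates, and set the remaining coordinates to zero. Let $\mf$ consist of all signed sums of the $m$ block sums, so that $\lambda=1$ and the maximum is the sum of the absolute block sums. Let $X_i=\pm1$ with probability $1/(8k)$ each and $X_i=0$ otherwise. Let $Y_i=\pm1/(2\sqrt k)$ with equal probabilities. Then $\ee U\le m/4$, while $\ee V\ge m/(2\sqrt3)$ by Khintchine's inequality. Hence $\ee V-\ee U\ge m/30$, and $M_pL^{1-1/p}\le Cm$.

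Theorem \ref{main} will be deduced from the next result, which shows that exponential tails cost no more than bounded ones. Its hypothesis is Sakhanenko's condition \cite{Sa}. A centered variable bounded by $K/2$ satisfies it.

\begin{thm}\label{exp}
Suppose that $\ee X_i=0$ and $\ee\bigl(|X_i|^3e^{|X_i|/K}\bigr)\le K\,\ee X_i^2$ for all $i$, and that the $Y_i$ are Gaussian. Then $\ww(U,V)\le C\lambda KL$.
\end{thm}

Free energies are covered uniformly in the temperature.

\begin{cor}\label{free}
For $\alpha>0$ let $F_\alpha=\alpha^{-1}\log\sum_{f\in\mf}e^{\alpha f}$. Each of the three bounds above also holds for $|\ee F_\alpha(\bbx)-\ee F_\alpha(\bby)|$. After adding $C/\alpha$, each holds for $\ww(F_\alpha(\bbx),F_\alpha(\bby))$.
\end{cor}

Two lines of earlier work are close to ours. Talagrand \cite{T} and Sharma \cite{Sh} compare expected maxima in terms of norms of the coefficient vectors. For symmetric bounded variables and coefficients $\pm\lambda$, their bounds are of order $\lambda n^{1/4}L^{3/4}$.

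The second line is the central limit theorem over rectangles, initiated by Chernozhukov, Chetverikov and Kato \cite{CCK}. For arbitrary correlations, the rate $n^{-1/2}$ was recently reached up to logarithms by Lopes and Masini \cite{LM} and by Chernozhukov, Chetverikov, Kato and Koike \cite{CCKK}. The optimal bound is due to He and Cheng \cite{HC}. Suppose that $\bbx$ is centered, $\bby$ is Gaussian, and every $f(\bbx)$ has variance at least $s^2$. Their theorem then bounds the Kolmogorov distance between $U$ and $V$ by $Cw\lambda M_pL^{1-1/p}/s$ for $p>2$, where $M_p$ is computed from $\bbx$ alone. Here $w\le\sqrt{2L}$ is the Gaussian width of the standardized family. For random signs with coefficients $\pm\lambda$ and $w\asymp\sqrt L$, this is vacuous once $L\gg n^{1/3}$. That excludes spin glasses, where $L\asymp n^{1/2}$. Theorem \ref{main} involves neither $s$ nor $w$, and in the same situation it is informative as long as $L=o(n)$. It does not contain the results of \cite{HC}, which concern a different metric and allow general vector summands.

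Our proof uses three devices that appear in these papers. The logistic smoothing is that of \cite{CCKK}. The control of third derivatives through log-concavity of first derivatives is found in \cite{LM,HC}. The entropy correction in Lemma \ref{scheme} is a variational, one-variable-at-a-time form of the implicit correction of \cite{HC}. We add two things to them. First, we integrate over all levels of the maximum. The term that is handled in \cite{HC} by boundary estimates then vanishes identically, and $s$ and $w$ disappear with it. Second, this integration leaves an additive error of order $\log n$, which we remove by replacing the variables in a suitable order and using the information bound of Lemma \ref{fisher}.

The method relies on the functions being affine. We obtain nothing new for nonlinear families, or for the Stieltjes transforms considered in \cite{C}.

Sections \ref{ground} and \ref{cut} contain the applications, and Section \ref{proofs} the proofs.

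\section{Ground state of the S-K model}\label{ground}

\subsection{Earlier work}
For an arbitrary function $H_0$ on $\{-1,1\}^N$, define
\[
S_N(J)=\max_{\sigma\in\{-1,1\}^N}\Bigl[H_0(\sigma)+\sum_{i<j}J_{ij}\sigma_i\sigma_j\Bigr].
\]
Let $G=(G_{ij})$ be i.i.d.\ standard Gaussian. When $H_0=0$, $S_N$ is the ground state energy of the Sherrington-Kirkpatrick model, and $N^{-3/2}\ee S_N(G)$ converges to a constant $P_*$ \cite{GT}. Carmona and Hu \cite{CH} and Chatterjee \cite{C} showed that the limit is universal. With bounded third moments, the error obtained in \cite{C} is of order $N^{-1/6}$, and we know of no better rate under that hypothesis.

\subsection{The rate $N^{-1/2}$}
Here $\lambda=1$ and $L\le(N+1)\log2$. Theorem \ref{exp} therefore gives the rate $N^{-1/2}$ at once for bounded couplings, and for i.i.d.\ couplings with an exponential moment. With three moments, Corollary \ref{moments} only returns $N^{-1/6}$, and the example following it shows that no general bound can do better. Combining Theorem \ref{exp} with the structure of the model does give more.

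\begin{thm}\label{sk}
Let the $J_{ij}$ be independent, with mean zero, variance one and $\ee|J_{ij}|^3\le\gamma$. Then for every $H_0$,
\[
|\ee S_N(J)-\ee S_N(G)|\le C\gamma^5N.
\]
\end{thm}

The Efron-Stein inequality gives $\mathrm{Var}\,S_N\le N^2/2$, so the same bound holds for $\ww(S_N(J),S_N(G))$. Next, let
\[
Z_N=\sum_\sigma\exp\Bigl(\frac{\beta}{\sqrt N}\sum_{i<j}J_{ij}\sigma_i\sigma_j+\beta h\sum_i\sigma_i\Bigr).
\]
By \eqref{gumbel} below, $\beta^{-1}\sqrt N\log Z_N$ is, up to an additive constant, an average of $S_N$ over random choices of $H_0$. Hence $N^{-1}\ee\log Z_N$ is within $C\gamma^5\beta N^{-1/2}$ of its Gaussian value, for all $\beta$ and $h$. The corresponding bound in \cite{C} grows like $\beta^3$.

\subsection{Sharpness}
The order $N$ in Theorem \ref{sk} cannot be improved. Take i.i.d.\ bounded couplings with third moment $\kappa_3\neq0$, and let $\beta h=1$. Let each coupling independently have this law with probability $r$, and be Gaussian otherwise. Writing $m_{ij}$ for the Gibbs average of $\sigma_i\sigma_j$, a fourth order Taylor expansion gives
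\[
\frac{d}{dr}\ee\log Z_N=-\frac{\kappa_3\beta^3}{3N^{3/2}}\sum_{i<j}\ee(m_{ij}-m_{ij}^3)+O(1).
\]
Consider the relative entropy of the Gibbs measure with respect to the product measure proportional to $e^{\sum\sigma_i}$. It is at most $2\beta N^{-1/2}\max_\sigma|\sum J_{ij}\sigma_i\sigma_j|$, whose mean is at most $C\beta N$ by \eqref{maxineq} below. It also dominates the sum of the relative entropies of the marginals on $\lfloor N/2\rfloor$ disjoint pairs. Symmetry and Pinsker's inequality give $\ee|m_{ij}-\tanh^2(1)|\le C\sqrt\beta$.

Thus for a small fixed $\beta$ and large $N$, the derivative has constant sign and is of order $\sqrt N$. By the averaging over $H_0$ described above, some $H_0$ produces a difference of order $N$. We make no claim of sharpness for the particular choice $H_0=0$.

\section{Maximum cuts of random graphs}\label{cut}

Let $\mathrm{MC}(N,p)$ be the size of the largest cut in the Erd\H{o}s-R\'enyi graph with $N$ vertices and edge probability $p$. Dembo, Montanari and Sen \cite{DMS} proved that for $p=D/N$, with $N\to\infty$ and then $D\to\infty$,
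\[
N^{-1}\mathrm{MC}(N,p)=D/4+P_*\sqrt{D/4}+o(\sqrt D)
\]
with high probability. The inequality \eqref{old} leads to an error $O(D^{1/3})$. In fact the error is $O(1)$, and a finite $N$ version holds at all densities.

\begin{cor}\label{maxcut}
For all $N\ge 2$ and $p\in[0,1]$, with $H_0=0$,
\[
\ee\,\mathrm{MC}(N,p)=\tfrac14pN^2+\tfrac12\sqrt{p(1-p)}\;\ee S_N(G)+R,\qquad|R|\le CN.
\]
\end{cor}

To see this, write the size of a cut as $\frac12\sum_{i<j}A_{ij}(1-\sigma_i\sigma_j)$, where $A$ is the adjacency matrix. By Theorem \ref{exp} with $K=2$, replacing $A_{ij}$ by $p-\sqrt{p(1-p)}\,G_{ij}$ changes the expected maximum by at most $CN$. The size of the cut becomes
\[
\frac p4\Bigl[N^2-\Bigl(\sum_i\sigma_i\Bigr)^2\Bigr]+\frac12\sqrt{p(1-p)}\sum_{i<j}G_{ij}(\sigma_i\sigma_j-1).
\]
Dropping the square gives the upper bound. For the lower bound, insert the maximizer of $\sum G_{ij}\sigma_i\sigma_j$, with a uniformly random overall sign. It is uniformly distributed on $\{-1,1\}^N$, because the law of $G$ is invariant under $G_{ij}\mapsto\tau_i\tau_jG_{ij}$ for any signs $\tau_i$. So the square has mean $N$, and the corollary follows.

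\section{Proofs}\label{proofs}

Let $d=|\mf|$ and write $(f(x))_{f\in\mf}=a+\sum_ix_iv_i$ with $a,v_i\in\rr^d$. The symbol $\|\cdot\|$ denotes the maximum norm, so $\|v_i\|\le\lambda$, and $|\cdot|$ denotes the Euclidean norm. We use four standard facts.

Pr\'ekopa's theorem \cite{P} says that integrating a log-concave function over some of its variables gives a log-concave function of the others.

The Brascamp-Lieb moment inequality \cite[Theorem 5.1]{BL} implies the following. If a centered vector $z$ has density $e^{-|z|^2/(2t)}$ times a log-concave function, then $\ee\langle z,v\rangle^4\le3t^2|v|^4$.

For independent centered $\xi_i$, symmetrization and the sub-Gaussian maximal inequality give
\begin{equation}\label{maxineq}
\ee\Bigl\|\sum_i\xi_iv_i\Bigr\|\le2\lambda\Bigl(2L\sum_i\ee\xi_i^2\Bigr)^{1/2}.
\end{equation}

Finally, if $\Gamma,\Gamma_1,\dots,\Gamma_d$ are i.i.d.\ standard Gumbel variables, then
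\begin{equation}\label{gumbel}
\max_j\,(x_j+\Gamma_j/\alpha)\overset{\text{law}}{=}\alpha^{-1}\log\sum_je^{\alpha x_j}+\Gamma/\alpha,
\end{equation}
and the maximizing index equals $j$ with probability proportional to $e^{\alpha x_j}$.

\bigskip
\noindent{\sc Proof of Theorem \ref{main} and its corollaries, given Theorem \ref{exp}.}
Write $X_i-\ee X_i=X_i'+X_i''$, where $X_i'$ and $X_i''$ are the centered versions of $X_i1_{\{|X_i|\le K\}}$ and $X_i1_{\{|X_i|>K\}}$. Absorb the means into $a$. By \eqref{maxineq}, deleting the $X_i''$ costs at most $C\lambda\sqrt{LT_1(K)}$ in the distance $\ww$.

Since $|X_i'|\le2K$, Theorem \ref{exp} lets us replace $X_i'$ by $\mathrm{sd}(X_i')G_i$, with $G_i$ standard Gaussian, at cost $C\lambda KL$. We have $|\mathrm{sd}(X_i)-\mathrm{sd}(X_i')|\le\mathrm{sd}(X_i'')$, so \eqref{maxineq} lets us pass on to $\mathrm{sd}(X_i)G_i$ at cost $C\lambda\sqrt{LT_1(K)}$. The same steps take $\bby$ to the same Gaussian vector. This proves the theorem.

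For Corollary \ref{moments}, take $K=M_pL^{-1/p}$. Then $T_1(K)\le M_p^pK^{2-p}$ if $p<\infty$, and $T_1(K)=0$ if $p=\infty$. For Corollary \ref{free}, apply the bounds to the family $\{f+\Gamma_f/\alpha\}$ conditionally on the $\Gamma_f$, and use \eqref{gumbel}. \hfill$\Box$

\bigskip
\noindent{\sc Proof of Theorem \ref{exp}.}
By scaling we may assume that $K=1$ and $\lambda=\epsilon$, where $\epsilon\le1/15$ is an absolute constant chosen in Lemma \ref{scheme}. The constants $C$ in the proofs of Lemmas \ref{curve} and \ref{scheme} do not depend on $\epsilon$. We must show that $\ww(U,V)\le CL$.

Let $\tau_i^2=\ee X_i^2$, discard the indices with $\tau_i=0$, and put $\mu(A)=\sum_{i\in A}\tau_i^2$ for a set $A$ of indices. The hypothesis implies $\tau_i\le1$ and $\ee X_i^4\le\tau_i^2$. Call a centered variable $\xi$ \emph{admissible} if it is one of the $X_i$, or is Gaussian with variance at most $1$, or is bounded by $3$. In each case
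\begin{equation}\label{adm}
\ee\bigl[(\xi^2+|\xi|^3)e^{|\xi|}\bigr]\le C\,\ee\xi^2.
\end{equation}

For a centered Gaussian vector $Z$ in $\rr^d$, possibly degenerate, define
\[
\phi_0(x)=1-\frac1{1+\sum_je^{x_j}},\qquad\phi(x)=\ee\phi_0(x+Z),\qquad q_j=\partial_j\phi.
\]
The function $\partial_j\phi_0=e^{x_j}(1+\sum_ke^{x_k})^{-2}$ is log-concave and takes values in $(0,1)$. By Pr\'ekopa's theorem the same holds for $q_j$. Differentiating $\partial_j\phi_0$ and averaging over $Z$ gives
\begin{equation}\label{derivs}
|\partial_vq_j|\le3\|v\|q_j,\qquad|\partial_v^2q_j|\le9\|v\|^2q_j,\qquad|\partial_v^2\phi|\le3\sum_jq_jv_j^2.
\end{equation}
The last bound follows from the first, which says that the $j$th row of the Hessian of $\phi$ has absolute sum at most $3q_j$.

A $1$-Lipschitz function $g$ is the difference of $g(u)+2u$ and $2u$. So it suffices to treat a fixed Lipschitz $g$ with $1\le g'\le3$. Let $\Lambda(x)=\log\sum_je^{x_j}$ and $\one=(1,\dots,1)$, and let $\zeta$ be an independent standard logistic variable. Then $\pp(\Lambda(x+Z)+\zeta>u)=\phi(x-u\one)$, so
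\[
\Phi_Z(x):=\ee g(\Lambda(x+Z)+\zeta)=g(0)+\int g'(u)\bigl[\phi(x-u\one)-1_{\{u<0\}}\bigr]du.
\]
The function $\Phi_0$ is $3$-Lipschitz for $\|\cdot\|$ and lies within $CL$ of $g(\max_jx_j)$. Our task is therefore to prove
\begin{equation}\label{goal}
\Bigl|\ee\Phi_0\Bigl(a+\sum X_iv_i\Bigr)-\ee\Phi_0\Bigl(a+\sum Y_iv_i\Bigr)\Bigr|\le CL.
\end{equation}

The first lemma bounds the error of one replacement by a Fisher information.

\begin{lmm}\label{curve}
Let $y:\rr\to\rr^d$ be a $C^1$ curve with $-\frac32\le y_j'\le-\frac12$ for all $j$, and let $\|v\|\le\epsilon$. Put $p_j(s,u)=q_j(y(u)+sv)$, denote derivatives in $s$ by dots, and set
\[
I(s)=\sum_j\int|y_j'(u)|\,\frac{\dot p_j(s,u)^2}{p_j(s,u)}\,du.
\]
Then
\begin{equation}\label{stab}
\sum_j\int|\ddot p_j(s,u)|\,du\le4I(s),\qquad e^{-|s|}I(0)\le I(s)\le e^{|s|}I(0).
\end{equation}
If $\xi$ and $\xi'$ are admissible with the same variance $\tau^2$, then
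\begin{equation}\label{swap}
\int\bigl|\ee\phi(y(u)+\xi v)-\ee\phi(y(u)+\xi'v)\bigr|\,du\le C\epsilon\tau^2I(0).
\end{equation}
\end{lmm}

\begin{proof}
We have $\sum_j|y_j'|p_j=-\partial_u\phi(y(u)+sv)$, whose integral is $1$ for every $s$. By \eqref{derivs} we may differentiate under the integral, so $\sum_j\int|y_j'|\ddot p_j\,du=0$. Log-concavity gives $\ddot p_j\le\dot p_j^2/p_j$. Hence
\[
\sum_j\int|y_j'||\ddot p_j|\,du=2\sum_j\int|y_j'|(\ddot p_j)_+\,du\le2I(s),
\]
which proves the first claim.

The derivative of $\dot p_j^2/p_j$ is $2\dot p_j\ddot p_j/p_j-\dot p_j^3/p_j^2$, and $|\dot p_j|\le3\epsilon p_j$. Thus $|I'(s)|\le15\epsilon I(s)\le I(s)$, which proves the second claim.

Finally, $\partial_s^3\phi(y(u)+sv)=\sum_jv_j\ddot p_j$ has $L^1(du)$ norm at most $4\epsilon e^{|s|}I(0)$. Taylor's formula with integral remainder and \eqref{adm} give \eqref{swap}.
\end{proof}

The second lemma absorbs these errors into a correction of the test function. It proves \eqref{goal} up to an additive logarithm.

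\begin{lmm}\label{scheme}
If $\epsilon$ is small enough, then for every set $B$ of indices and every $a\in\rr^d$,
\[
\Bigl|\ee\Phi_0\Bigl(a+\sum_{i\in B}X_iv_i\Bigr)-\ee\Phi_0\Bigl(a+\sum_{i\in B}Y_iv_i\Bigr)\Bigr|\le C\bigl[L+\log(1+\mu(B))\bigr].
\]
\end{lmm}

\begin{proof}
\emph{The correction.} Fix $\kappa\in\{\frac19,-\frac19\}$. Let $Z$ be a sum of some of the $Y_iv_i$ with $i\in B$, and define
\begin{equation}\label{star}
\phi^*(x)=\max_{b\in\rr^d}\Bigl[\kappa^{-1}\phi(x+b)-\sum_je^{b_j/\kappa}\Bigr].
\end{equation}
The derivative of the bracket in $b_j$ has the sign of $\kappa\log q_j(x+b)-b_j$. By \eqref{derivs}, the map $b\mapsto(\kappa\log q_j(x+b))_j$ is a contraction for $\|\cdot\|$ with constant $1/3$. Let $b(x)$ be its fixed point.

On each face of a sufficiently large cube $[-R,R]^d$, the bracket increases in the inward direction. Its maximum over the cube is therefore attained at the only critical point, $b(x)$. So $b(x)$ attains the maximum in \eqref{star}. The map $x\mapsto b(x)$ is smooth by the implicit function theorem, and it is $\frac12$-Lipschitz by the contraction property.

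Put $D=\kappa^{-1}\phi-\phi^*$. Since $b_j(x)/\kappa<0$ and $\phi$ is increasing in each coordinate, $D\ge0$. We claim that for all $x$,
\begin{equation}\label{cost}
\int D(x-u\one)\,du\le C\bigl[L+\log(1+\mu(B))\bigr].
\end{equation}
Let $M=\Lambda(x+Z)+\zeta$ and $A=1+\ee|M-\Lambda(x)|$. By \eqref{maxineq}, $A\le C(1+\sqrt{L\mu(B)})$. Let $r(u)=\log(dA)+|u-\Lambda(x)|/A$. Testing \eqref{star} with $b=-\kappa r(u)\one$ gives
\[
D(x-u\one)\le9\,\pp\bigl(|M-u|\le r(u)/9\bigr)+A^{-1}e^{-|u-\Lambda(x)|/A}.
\]
As $r$ is $1$-Lipschitz, the event on the right implies $|M-u|\le r(M)/8$. So the integral in \eqref{cost} is at most $\frac94\ee r(M)+2\le C(1+\log(dA))$, which proves the claim.

\emph{One replacement.} Define
\[
\Psi_Z(x)=\kappa^{-1}\Phi_Z(x)-\int g'(u)D(x-u\one)\,du.
\]
Take an index $i\in B$ that does not occur in $Z$, drop it from the notation, and let $\tilde Z=Z+Yv$. We shall prove that
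\begin{equation}\label{step}
\ee\Psi_Z(x+Xv)\ge\Psi_{\tilde Z}(x).
\end{equation}
Objects built from $\tilde Z$ carry a tilde. The difference of the two sides of \eqref{step} is $\int g'(u)\Delta(u)\,du$, where
\[
\Delta(u)=\ee\phi^*(x-u\one+Xv)-\tilde\phi^*(x-u\one).
\]
The integral converges absolutely by \eqref{cost}.

The curve $y(u)=x-u\one+\tilde b(x-u\one)$ satisfies the hypothesis of Lemma \ref{curve}. We use the notation of that lemma, with the $q_j$ built from $Z$. Then
\[
\tilde\phi^*(x-u\one)=\kappa^{-1}\ee\phi(y+Yv)-\sum_j\tilde q_j(y),
\]
and $\tilde q_j(y)=\ee p_j(Y,u)\le Cp_j(0,u)$. Put
\[
c_j(u)=\frac{\dot p_j(0,u)}{p_j(0,u)},\qquad Q(u)=\sum_jp_j(0,u)c_j(u)^2.
\]
Then $|c_j|\le3\epsilon$ and $\frac23I(0)\le\int Q\,du\le2I(0)$.

Let $0<\theta\le1$. Testing \eqref{star} with $b=\tilde b(x-u\one)+\kappa\theta Xc$ gives
\[
\phi^*(x-u\one+Xv)\ge\kappa^{-1}\phi(y+Xv+\kappa\theta Xc)-\sum_j\tilde q_j(y)e^{\theta Xc_j}.
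\]
By Taylor's formula and \eqref{derivs}, the first term on the right is at least
\[
\kappa^{-1}\phi(y+Xv)+\theta X\sum_jc_jp_j(X,u)-C\theta^2X^2e^{|X|}Q(u).
\]
Also $\ee e^{\theta Xc_j}\le1+C\theta^2\tau^2c_j^2$ by \eqref{adm}. Therefore
\[
\Delta(u)\ge\kappa^{-1}\bigl[\ee\phi(y+Xv)-\ee\phi(y+Yv)\bigr]+\theta\sum_jc_j\ee[Xp_j(X,u)]-C\theta^2\tau^2Q(u).
\]
Expanding $p_j(\cdot,u)$ at $0$, we have
\[
\sum_jc_j\ee[Xp_j(X,u)]=\tau^2Q(u)+\sum_jc_j\,\ee\Bigl[X\int_0^X(X-s)\ddot p_j(s,u)\,ds\Bigr].
\]
By \eqref{stab} and \eqref{adm}, the last sum has $L^1(du)$ norm at most $C\epsilon\tau^2I(0)$. Combining this with \eqref{swap} and $1\le g'\le3$, we get
\[
\int g'(u)\Delta(u)\,du\ge\tau^2I(0)\bigl(\tfrac23\theta-C\theta^2-C\epsilon\bigr).
\]
Choose first $\theta$ and then $\epsilon$ so that the last factor is nonnegative. This proves \eqref{step}.

\emph{Conclusion.} Let $S=\sum_{i\in B}X_iv_i$ and $Z_B=\sum_{i\in B}Y_iv_i$. Using $D\ge0$, then \eqref{step} once for each $i\in B$, and then \eqref{cost}, we obtain
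\begin{align*}
\kappa^{-1}\ee\Phi_0(a+S)&\ge\ee\Psi_0(a+S)\ge\Psi_{Z_B}(a)\\
&\ge\kappa^{-1}\ee\Phi_0(a+Z_B)-C\bigl[L+\log(1+\mu(B))\bigr].
\end{align*}
The two signs of $\kappa$ give the two required inequalities.
\end{proof}

The third lemma shows that no logarithm is lost when Gaussian noise is present in every coordinate.

\begin{lmm}\label{fisher}
Let $Z=\sum_it_iG_iv_i$, where $G=(G_i)$ is standard Gaussian and the $t_i$ are real numbers. Let $I_i(x)$ be the quantity $I(0)$ of Lemma \ref{curve} for $y(u)=x-u\one$ and $v=v_i$. Then $\sum_it_i^2I_i(x)\le CL$ for every $x$.
\end{lmm}

\begin{proof}
Let $\pi_{j,u}=\partial_j\phi_0(x-u\one+Z)$. For each value of $G$ we have $\sum_j\int\pi_{j,u}\,du=1$. So there is a random pair $(\mathsf j,\mathsf u)$ with conditional density $\pi_{j,u}$ given $G$. Its unconditional density is $\bar q_j(u)=q_j(x-u\one)$. Gaussian integration by parts gives $t_i\partial_{v_i}q_j(x-u\one)=\ee[G_i\pi_{j,u}]$. Hence
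\[
\sum_it_i^2I_i(x)=\ee\bigl|\ee[G\mid\mathsf j,\mathsf u]\bigr|^2.
\]

Write $Z_j=\langle z_j,G\rangle$, and let $P_j$ be the orthogonal projection onto $\rr z_j$. The component $P_{\mathsf j}G$ contributes at most $\ee\max_j|P_jG|^2\le CL$.

For the orthogonal component, let $k(t)=e^t(1+e^t)^{-2}$. Then $\pi_{j,u}\le k(x_j-u+Z_j)$, and $m_j(u)=\ee k(x_j-u+Z_j)$ is a probability density in $u$. If $\eta\perp z_j$, then $\langle\eta,G\rangle$ is independent of $Z_j$. Hence
\[
\bigl\langle\eta,\ee[G\mid j,u]\bigr\rangle\le\log\ee\bigl[e^{\langle\eta,G\rangle}\mid j,u\bigr]\le\frac{|\eta|^2}2+\log\frac{m_j(u)}{\bar q_j(u)}.
\]
Taking $\eta=\ee[G-P_jG\mid j,u]$ shows that $|\eta|^2\le2\log(m_j(u)/\bar q_j(u))$. By Jensen's inequality, the average of this bound under $\bar q$ is at most $2\log\sum_j\int m_j\,du=2\log d$.
\end{proof}

We can now prove \eqref{goal}, beginning with the order of replacement. For a nonempty set $A$ of indices, let $\Sigma_A=\sum_{i\in A}\tau_i^2v_iv_i^{\top}$, with pseudoinverse $\Sigma_A^+$. Since $\sum_{i\in A}\tau_i^2v_i^\top\Sigma_A^+v_i\le d$, some $i\in A$ satisfies $v_i^\top\Sigma_A^+v_i\le d/\mu(A)$. As $v_i$ lies in the range of $\Sigma_A$, this means that $v_iv_i^\top\preceq(d/\mu(A))\Sigma_A$.

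Starting from the set of all indices, remove such an index as long as $\mu(A)>4d^3$. Relabel so that the removed indices are $1,\dots,m$, in that order. Let $A_i=\{i,\dots,n\}$, $\mu_i=\mu(A_i)$ and $B=A_{m+1}$. For $i\le m$ we have $\tau_i^2d/\mu_i\le\frac12$, and therefore
\begin{equation}\label{lev}
\tfrac12\Sigma_{A_{i+1}}\succeq\frac{\mu_i}{4d}\,v_iv_i^\top.
\end{equation}
The replacement proceeds in three stages.

First, replace $X_i$ by $Y_i$ for $i\in B$. Since $\mu(B)\le4d^3$, Lemma \ref{scheme}, applied conditionally on the other variables, bounds the cost by $CL$. If $m=0$ we are done.

Second, for $i\le m$ let $\xi_i$ be a centered two-point variable with variance $\tau_i^2/2$ and third moment $\ee X_i^3$. Its values $b_1$ and $-b_2$ are determined by $b_1b_2=\tau_i^2/2$ and $b_1-b_2=2\ee X_i^3/\tau_i^2\in[-2,2]$, so $|\xi_i|\le3$. For $i=m,m-1,\dots,1$ in turn, replace $X_i$ by $\xi_i+\tau_iG_i/\sqrt2$, all the new variables being independent. The old and new variables share three moments, and their fourth moments are at most $C\tau_i^2$.

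By \eqref{lev}, when $X_i$ is replaced the other terms contain an independent summand distributed as $N(0,\mu_i/(4d))\,v_i$. As a function of the $i$th variable, the expectation of $\Phi_0$ is thus a $1$-Lipschitz function convolved with $N(0,\mu_i/(4d))$. Its fourth derivative is at most $C(d/\mu_i)^{3/2}$ in absolute value. Since $\tau_i^2=\mu_i-\mu_{i+1}$ and $\mu_{m+1}\ge4d^3-1\ge d^3$, the cost of this stage is at most
\[
C\sum_{i\le m}\tau_i^2(d/\mu_i)^{3/2}\le Cd^{3/2}\int_{d^3}^\infty t^{-3/2}\,dt\le C.
\]

Third, we replace each $\xi_i$ by a centered Gaussian variable $\xi_i'$ of the same variance. Condition on the $Y_i$ with $i\in B$ and absorb them into $a$. Let $Z=\sum_{i\le m}\tau_iG_iv_i/\sqrt2$. We use a random interpolation, as in the randomized Lindeberg method of Deng and Zhang \cite{DZ}. Independently for each $i$, let $\eta_i$ equal $\xi_i$ with probability $r$ and $\xi_i'$ otherwise. Put $S=a+\sum_{i\le m}\eta_iv_i$ and $S_i=S-\eta_iv_i$. By \eqref{swap},
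\begin{align*}
\Bigl|\frac d{dr}\ee\Phi_Z(S)\Bigr|&=\Bigl|\sum_{i\le m}\ee\bigl[\Phi_Z(S_i+\xi_iv_i)-\Phi_Z(S_i+\xi_i'v_i)\bigr]\Bigr|\\
&\le C\sum_{i\le m}\tau_i^2\,\ee I_i(S_i).
\end{align*}
By \eqref{stab} and independence, $\ee I_i(S)\ge\ee e^{-|\eta_i|}\,\ee I_i(S_i)\ge e^{-1}\ee I_i(S_i)$. Lemma \ref{fisher} now bounds the derivative by $CL$.

After this stage every variable is Gaussian with the correct variance. This proves \eqref{goal} and the theorem. \hfill$\Box$

\bigskip
\noindent{\sc Proof of Theorem \ref{sk}.}
We show that a Gaussian block of $b$ spins makes the third derivative in a neighbouring coupling of order $1/b$, whatever the rest of the Hamiltonian may be. The first step is a bound on the local field at a single site.

\begin{lmm}\label{field}
Let $B$ be a set of $b\ge1$ sites and let $i\notin B$. Let $W_{kl}$ $(k<l$ in $B)$ and $z_k$ $(k\in B)$ be independent standard Gaussian variables, and let $H$ be any function on $\{-1,1\}^N$. Put
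\[
R(\sigma)=H(\sigma)+\sum_{k<l}W_{kl}\sigma_k\sigma_l,\qquad y(\sigma)=\sigma_i\sum_{k\in B}z_k\sigma_k.
\]
If $\sigma^*$ maximizes $R+y$, then $\ee\,y(\sigma^*)_+^2\le Cb$.
\end{lmm}

\begin{proof}
Complete $W$ to a symmetric matrix with independent $N(0,2)$ diagonal entries. Let $t=1/(10\sqrt b)$ and $A=W+tzz^\top$. Let $\sigma^0$ be a maximizer of $R$, chosen as a function of $W$. Let $\hat\sigma$ be a maximizer, chosen as a function of $A$, of
\[
H(\sigma)+\sum_{k<l}A_{kl}\sigma_k\sigma_l=R(\sigma)+\tfrac t2\bigl(y(\sigma)^2-|z|^2\bigr).
\]
Since $2y\le\frac t2y^2+\frac2t$,
\[
R(\sigma^0)+y(\sigma^0)+y(\sigma^*)\le R(\sigma^*)+2y(\sigma^*)\le R(\hat\sigma)+\tfrac t2y(\hat\sigma)^2+\tfrac2t.
\]
As $R(\hat\sigma)\le R(\sigma^0)$, this gives $y(\sigma^*)\le\frac2t+\frac t2y(\hat\sigma)^2-y(\sigma^0)$. By independence, $\ee y(\sigma^0)^2=b$. It remains to prove that $\ee y(\hat\sigma)^4\le Cb^2$.

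The conditional density of $z$ given $A$ is proportional to
\[
\exp\bigl(-\tfrac12|z|^2+\tfrac t2z^\top Az-\tfrac{t^2}4|z|^4\bigr).
\]
If $t\|A\|_{\mathrm{op}}\le\frac12$, this density is even and equals $e^{-|z|^2/4}$ times a log-concave function. The Brascamp-Lieb inequality then gives $\ee[y(\hat\sigma)^4\mid A]\le12b^2$.

The condition on $A$ holds when $\|W\|_{\mathrm{op}}\le4\sqrt b$ and $|z|^2\le4b$. By the standard Gaussian bounds, it therefore fails with probability at most $Ce^{-b/C}$. On that event we use $y^4\le b^2|z|^4$ and the Cauchy-Schwarz inequality, and get a contribution of at most $Cb^2$.
\end{proof}

\begin{lmm}\label{edge}
Let $i\ne j$, let $B$ be a set of $b\ge0$ other sites, and let $0<s\le1$. Let $E$ be the set of pairs that lie inside $B$ or join $B$ to $\{i,j\}$. For any function $H$ on $\{-1,1\}^N$, put
\[
\psi(x)=\ee\max_\sigma\Bigl[H(\sigma)+s\sum_{kl\in E}G_{kl}\sigma_k\sigma_l+x\sigma_i\sigma_j\Bigr].
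\]
If $\xi$ and $\xi'$ have mean zero and variance one, then
\[
|\ee\psi(\xi)-\ee\psi(\xi')|\le\frac{C(\ee|\xi|^3+\ee|\xi'|^3)}{s^2(1+b)}.
\]
\end{lmm}

\begin{proof}
The function $\psi$ is $1$-Lipschitz, which settles the case $b=0$. For $b\ge1$, define $\psi_\beta$ by replacing the maximum with $\beta^{-1}\log\sum_\sigma e^{\beta[\cdots]}$. Since $\psi_\beta\to\psi$ uniformly as $\beta\to\infty$, it suffices to prove that $|\psi_\beta'''|\le C/(s^2b)$.

Let $p_\sigma$ be the Gibbs weights and $P_\sigma(x)=\ee p_\sigma$. Then $\psi_\beta'=\sum_\sigma\sigma_i\sigma_jP_\sigma$. The $P_\sigma$ sum to $1$, and they are log-concave by Pr\'ekopa's theorem. As in Lemma \ref{curve},
\[
|\psi_\beta'''|\le\sum_\sigma|P_\sigma''|\le2\sum_\sigma(P_\sigma')^2/P_\sigma.
\]

Put $\delta_{kl}(\sigma)=\sum_{\sigma'}p_{\sigma'}(1-\sigma_k\sigma_l\sigma_k'\sigma_l')\ge0$. The derivative of $p_\sigma$ with respect to the coefficient of $\sigma_k\sigma_l$ in the Hamiltonian is $\beta\sigma_k\sigma_lp_\sigma\delta_{kl}(\sigma)$. Moreover $\delta_{ij}\le\delta_{ik}+\delta_{jk}$, because $1-ee'\le(1-e)+(1-e')$ for signs $e,e'$. Averaging over $k\in B$ and integrating by parts in $G_{ik}$ and $G_{jk}$, we find
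\[
|P_\sigma'|=\beta\,\ee[p_\sigma\delta_{ij}(\sigma)]\le\frac1{sb}\,\ee\bigl[p_\sigma\,(y_i(\sigma)+y_j(\sigma))\bigr],
\]
where $y_i(\sigma)=\sigma_i\sum_{k\in B}G_{ik}\sigma_k$ and $y_j$ is defined likewise. The Cauchy-Schwarz inequality gives
\[
\sum_\sigma\frac{(P_\sigma')^2}{P_\sigma}\le\frac2{s^2b^2}\,\ee\sum_\sigma p_\sigma\bigl[y_i(\sigma)_+^2+y_j(\sigma)_+^2\bigr].
\]

A sample from the Gibbs measure is the maximizer of the Hamiltonian perturbed by i.i.d.\ variables $\Gamma_\sigma/\beta$. Condition on these and on the $G_{jk}$, divide the Hamiltonian by $s$, and apply Lemma \ref{field}. This yields $\ee\sum_\sigma p_\sigma y_i(\sigma)_+^2\le Cb$. The same bound holds for $y_j$.
\end{proof}

To use the last lemma we first create Gaussian couplings, by means of Theorem \ref{exp}. Note that $\gamma\ge1$. Fix a pair $e$, and let $\nu$ be the law of $J_e$. The Cauchy-Schwarz inequality gives $\ee|J_e|\ge1/\gamma$, while $\ee(|J_e|;|J_e|>2\gamma)\le1/(4\gamma)$. So the restrictions of $\nu$ to $(0,2\gamma]$ and to $[-2\gamma,0)$ each have first absolute moment at least $1/(4\gamma)$.

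Multiplying one of these restrictions by a factor in $(0,1]$ and adding the other, we obtain a measure $\nu'\le\nu$ on $[-2\gamma,2\gamma]$ with $\int x\,d\nu'=0$ and $\int|x|\,d\nu'\ge1/(2\gamma)$. Let $\rho_e$ be its mass, and let $s_e^2$ be the variance of $\nu'/\rho_e$. Both are at least $s^2$, where $s:=1/(2\gamma)$.

Let the $J_e'$ be independent with laws $\nu-\nu'+\rho_eN(0,s_e^2)$. They have mean zero and variance one, and $\ee|J_e'|^3\le2\gamma$. Condition on which couplings are drawn from the component $\nu'$, and on the values of the others. Theorem \ref{exp} with $K=4\gamma$ then gives
\begin{equation}\label{seed}
|\ee S_N(J)-\ee S_N(J')|\le C\gamma N.
\end{equation}

Each $J_e'$ can be written as $s\chi_eG_e'+R_e$. Here $\chi_e$ is Bernoulli with mean $\rho_e\ge s^2$, and $G_e'$ is standard Gaussian and independent of $(\chi_e,R_e)$. A standard Gaussian coupling has the same form with $\chi_e=1$.

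Now replace $J_{ij}'$ by $G_{ij}$, for $i<j$, one pair at a time and in order of increasing $j$. When the pair $ij$ is reached, all couplings inside $\{1,\dots,j-1\}$ are already standard Gaussian. Let
\[
B=\{k<j:\ k\ne i,\ \chi_{kj}=1\}.
\]
Then $\chi_e=1$ on the whole set $E$ of Lemma \ref{edge}. Condition on everything except the coupling $ij$ and the $G_e'$ with $e\in E$. The lemma bounds the cost of the replacement by $C\gamma s^{-2}\,\ee(1+|B|)^{-1}$.

The size of $B$ stochastically dominates a binomial variable with parameters $j-2$ and $s^2$, so $\ee(1+|B|)^{-1}\le s^{-2}/(j-1)$. Summing over the $j-1$ values of $i$ and then over $j$, we obtain
\[
|\ee S_N(J')-\ee S_N(G)|\le C\gamma s^{-4}N\le C\gamma^5N.
\]
Together with \eqref{seed}, this proves the theorem. \hfill$\Box$

\end{document}
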